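\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\one}{\mathbf 1}
\newcommand{\Coh}{\mathsf C}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\im}{Im}

\title[Hilbertian approximations of Wasserstein distances]{Nearly sharp bounds for Hilbertian approximations of Wasserstein distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

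\begin{abstract}
We determine how well the Wasserstein distance $W_p$, $1<p\le2$, can be approximated by a distance which, like the sliced Wasserstein distance, comes from a map into Hilbert space.
First, we show that, already in the plane, every such distance loses a factor $\exp(c\sqrt{\log(1/\varrho)})$ at scale $\varrho$.
Second, we deduce that planar $n$-point clouds require distortion $\exp(c\sqrt{\log n})$ in $L^1$, so the logarithmic embeddings known for $p=1$ have no polylogarithmic counterpart.
Finally, we construct a distance that nearly attains the first bound.
The optimal loss is therefore $\exp((\log(1/\varrho))^{1/2+o(1)})$ in every dimension $d\ge2$.
\end{abstract}

\maketitle

\section{Introduction}

The Wasserstein distance $W_p$ is costly to evaluate and its geometry is not linear, so it is often replaced by a distance between feature vectors. A standard replacement is the sliced Wasserstein distance \cite{RPDB},
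\[
SW_p(\mu,\nu):=\Big(\int_{\mathbb S^{d-1}}W_p^p(\theta_\#\mu,\theta_\#\nu)\,d\theta\Big)^{1/p},
\]
which is the $L^p$ distance between the quantile functions of the one-dimensional projections. For $1\le p\le 2$, Schoenberg's theorem says that the $p$th power of an $L^p$ distance, or of a Euclidean distance, is a squared Hilbert distance. Thus $SW_p$ is an instance of the following notion, as is the distance induced by any $1$-Lipschitz map into $L^p$.

\begin{definition}
A \emph{Hilbertian surrogate} for $W_p$ is a function $S(\mu,\nu)=\|\Phi(\mu)-\Phi(\nu)\|^{2/p}$ satisfying $S\le W_p$, where $\Phi$ is an arbitrary map into a real Hilbert space.
\end{definition}

The quality of a surrogate is measured by reverse inequalities on the unit ball, such as
\begin{equation}\label{eq:holder}
W_p(\mu,\nu)\le C\,S(\mu,\nu)^\alpha\qquad\text{for all }\mu,\nu\in\cP(B_1).
\end{equation}
For slicing, the best exponents are now known. After Bonnotte's first bound \cite{Bon}, Carlier, Figalli, M\'erigot, and Wang \cite{CFMW} found the exponent $1/d$ for $SW_1$. Niles-Weed and Shkrob \cite{NWS} proved that the exponent $2/(d+2)$ of Bobkov and G\"otze \cite{BG} is optimal for the max-sliced variant. Zighem \cite{Zig} then settled all $p$; for $SW_2$ the answer is $2/(d+2)$. Other standard feature maps also lose a power. The exponents for kernel mean embeddings decay with the dimension \cite{LM}, and linearized optimal transport, which expands distances, has H\"older exponent $1/3$ for a uniform source \cite{OAI}.

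Is this loss a defect of those particular constructions, or must every surrogate suffer it? For $p=1$ the answer is classical. The tree embeddings of Charikar \cite{Cha} and Indyk and Thaper \cite{IT} map $W_1$ on an $n$-point ground space into $L^1$ with distortion $O(\log n)$, and this is optimal even on planar grids \cite{NS,GO,GORY}. For $p=2$, Andoni, Naor, and Neiman \cite{ANN16,ANN18} showed that $n$-point clouds in $\R^3$ need distortion $\gtrsim\sqrt{\log n}$, whereas embeddings by sorted projections have polynomial distortion \cite{DWTLB}. As far as we know, a polylogarithmic embedding had not been excluded in any dimension.

Our main result excludes it for every $p\in(1,2]$, already in the plane.

\begin{thm}\label{thm:lower}
Let $1<p\le2$. There exist $c_p,\varrho_p>0$ such that for every $d\ge2$, every Hilbertian surrogate $S$ for $W_p$ on $\cP(B_1)$, and every $\varrho\in(0,\varrho_p]$, some $\mu,\nu\in\cP(B_1)$ satisfy
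\[
W_p(\mu,\nu)\ge\varrho,\qquad S(\mu,\nu)\le\varrho\exp\big(-c_p\sqrt{\log(1/\varrho)}\big).
\]
\end{thm}

The obstruction persists for point clouds, and for the target $L^1$, which contains isometric copies of Hilbert space and of $L^p$. Let $\mathcal C_n$ be the set of measures $\frac1n\sum_{i=1}^n\delta_{x_i}$ with $x_i\in\{1,\dots,n\}^2$.

\begin{thm}\label{thm:clouds}
For $1<p\le2$ and all large $n$, every embedding of $(\mathcal C_n,W_p)$ into $L^1$ has distortion at least $\exp(c_p\sqrt{\log n})$.
\end{thm}

Our second main result shows that the square root in Theorem~\ref{thm:lower} is the correct power.

\begin{thm}\label{thm:upper}
Let $1\le p\le2$ and $d\ge1$. There is a Hilbertian surrogate $S$ for $W_p$ on $\cP(B_1)$ such that, for $\mu\ne\nu$ and $\lambda:=\log(10/W_p(\mu,\nu))$,
\[
W_p(\mu,\nu)\le\exp\big(C_d\sqrt{\lambda\log\lambda}\big)\,S(\mu,\nu).
\]
In particular, \eqref{eq:holder} holds for every $\alpha<1$.
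\end{thm}

The curse of dimensionality in the exponent of \eqref{eq:holder} can therefore be removed entirely, with no assumption on the measures. Theorem~\ref{thm:upper} follows from a bound that uses no Euclidean structure.

\begin{thm}\label{thm:general}
Let $0<\delta\le\frac12$, let $X$ be a compact metric space of diameter at most $1$ covered by $N$ balls of radius $\delta/20$, and set $H:=\log(10N/\delta)$. There is a Hilbertian surrogate $S$ for $W_2$ on $\cP(X)$ such that
\[
W_2\le\exp\big(C\sqrt{\log(H/\delta)\log H}\big)\,(S+\delta),
\]
where $C$ is a universal constant.
\end{thm}

A factor $\sqrt{\log\log(1/\varrho)}$ in the exponent separates Theorems~\ref{thm:lower} and~\ref{thm:upper}, and we do not know which is tight. We make no claim that our surrogate is fast to evaluate.

\subsection*{Organization}
Section~\ref{sec:lower} contains the proofs of Theorems~\ref{thm:lower} and~\ref{thm:clouds}, and Section~\ref{sec:upper} those of Theorems~\ref{thm:upper} and~\ref{thm:general}. The two sections are independent, and each has its own parameters.

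\subsection*{Notation}
The relation $a\lesssim b$ means $a\le Cb$ with $C$ universal; subscripts list further dependence. For positive measures of equal mass, $W_p^p$ is the least cost $\int|x-y|^p$ of a coupling. It is subadditive under sums of measures. For $v$ in a complex Hilbert space, $\Coh(v):=e^{-\|v\|^2/2}\bigoplus_{j\ge0}v^{\otimes j}/\sqrt{j!}$ is the coherent state of $v$ \cite{Bar}. With inner products linear in the second argument,
\begin{equation}\label{eq:coh}
\langle\Coh(v),\Coh(v')\rangle=\exp\big(-\tfrac12\|v-v'\|^2+\mathrm i\im\langle v,v'\rangle\big).
\end{equation}

\section{A lower bound for every Hilbertian surrogate}\label{sec:lower}

Fix $p\in(1,2]$, the integer $q:=\lceil p/(p-1)\rceil$, and a large integer $h$. Set
\begin{gather*}
L:=2h,\qquad D:=2^{h/4},\qquad B:=2^h,\qquad M:=2^{2qh},\qquad w:=M^2,\\
N_l:=(Lw)^l,\qquad k:=N_h,\qquad T:=k^{q+2}.
\end{gather*}

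\begin{prop}\label{prop:core}
For $h$ large in terms of $p$, there is a family of measures on $[0,k]^2$, with a common total mass at most $6kT$, having the following property. If $\Phi$ maps the family into a real Hilbert space and $\|\Phi(\mu)-\Phi(\nu)\|^2\le W_p^p(\mu,\nu)$ for all pairs, then some pair satisfies
\[
W_p^p(\mu,\nu)\ge k/16,\qquad\|\Phi(\mu)-\Phi(\nu)\|^2\le2k/D.
\]
\end{prop}

This implies Theorem~\ref{thm:lower}. Indeed, normalize the measures and dilate them by a factor at most $1/(2k)$, so that they lie in a planar section of $B_1$. This multiplies $W_p^p$ by a constant. Since $\log k\asymp_ph^2$, for small $\varrho$ we can choose $h\asymp_p\sqrt{\log(1/\varrho)}$ and the dilation so that this constant is $16\varrho^p/k$. We obtain a pair with $W_p\ge\varrho$ and $S^p\le32\cdot2^{-h/4}\varrho^p$.

\subsection{Heuristics: nested valves}
This subsection only motivates the proof. When $p>1$, mass travels almost for free along a segment of high density, since each particle needs to move only slightly. A segment of adjustable density between two reservoirs therefore acts as a valve. After a Fourier transform in the contents of the reservoirs, a map into Hilbert space becomes a random potential on the reservoirs. To detect a flow from left to right, this potential must drop from left to right.

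Now join two reservoirs by many parallel arms, each consisting of $L$ valves in series, and open one valve in every arm. Flow through open valves is cheap, so the mean drop across them must nearly vanish. On the other hand, one arm carries so little mass that the \emph{typical} drop across a valve cannot depend on whether it is open. The typical drop must then be cancelled by rare large drops of the opposite sign, and this doubles the mean absolute drop. Replacing each valve by a copy of the whole device, $h$ times over, gives a factor $2^h$ in a picture of size $2^{O_p(h^2)}$.

Dense wires with gaps were used in \cite{ANN18}, and recursive series--parallel graphs are a classical source of distortion \cite{NR}. Reducing to translation-invariant kernels goes back to \cite{AMM}; see also \cite{AKR}.

\subsection{Steps of the construction}

\subsubsection*{The measures}
The \emph{edges} are the $k$ unit segments $[i-1,i]\times\{jL^h\}$ with $1\le i\le L^h$ and $1\le j\le w^h$. They form an array with $w^h$ rows and $L^h$ columns, which we call the \emph{block} of level $0$. For $1\le l\le h$, cut each block of level $l-1$ horizontally into $w$ equal \emph{arms}, and cut each arm vertically into $L$ equal blocks of level $l$. There are $N_l$ blocks of level $l$.

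The \emph{walls} are the left and right sides of the whole array, together with the vertical segments that separate consecutive blocks of an arm. Each of the latter runs from the bottom row of its arm to the top row, and may be a point. The walls are disjoint, have length at most $k$, and form a set $U$ with $|U|\le2k$. Each vertical side of a block lies in a single wall. In particular, an edge $e$ joins a wall $e^-$ on its left to a wall $e^+$ on its right. For a real function $f$ on the edges, put $\partial f:=\sum_ef_e(\one_{e^+}-\one_{e^-})\in\R^U$.

A \emph{configuration} $\omega$ marks one block in every arm, at every level. Set $a_e:=M^l$, where $l$ is the largest level of a marked block containing $e$. If there is no such block, set $a_e:=1$ and call $e$ \emph{light}. Note that $a_e\le k$. Let $Z:=\{b\in\R^U:\sum_ub_u=0\}$, and let $Z_T$ be its Euclidean ball of radius $T$. Writing $\lambda_e$ and $\lambda_u$ for the uniform probability measures on edges and walls, define
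\[
\mu_{\omega,b}:=\sum_ea_e(\lambda_e-\lambda_{e^-})+\sum_{u\in U}(3T+b_u)\lambda_u,\qquad b\in Z_T.
\]
Every $\lambda_u$ has total coefficient at least $T$, and the total mass is $3T|U|$.

\subsubsection*{Transport estimates}
Put $\cost(f):=\sum_e|f_e|\min\{1,|f_e|/a_e\}^{p-1}$.

\begin{lem}\label{lem:transport}
Let $b,b+\partial f\in Z_T$ and $\|f\|_\infty\le k$. Then:
\begin{enumerate}[(i)]
\item $W_p^p(\mu_{\omega,b},\mu_{\omega,b+\partial f})\lesssim\cost(f)$;
\item $W_p^p(\mu_{\omega,b},\mu_{\omega',b})\lesssim\sum_e|a_e(\omega)-a_e(\omega')|$;
\item if $f\equiv1$, then $W_p^p(\mu_{\omega,b},\mu_{\omega,b+\partial f})\ge k/16$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x$ lie on a wall $u$, let $\tau\ge T/k$, and let $0\le m\le k$. The monotone coupling of $\tau\lambda_u$ with $(\tau-m)\lambda_u+m\delta_x$ moves no point farther than $km/\tau$. Since $q(p-1)\ge p$, its cost is at most
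\begin{equation}\label{eq:wall}
\tau(km/\tau)^p\le m(m/k)^{p-1}.
\end{equation}
Allot to each edge the measure $a_e\lambda_e+(T/k)(\lambda_{e^-}+\lambda_{e^+})$. These measures sum to at most $\mu_{\omega,b}$, so by subadditivity we may treat the edges separately.

(i) Let $m=|f_e|$. Gather mass $m$ from one wall at the endpoint of $e$, carry it to the other endpoint, and spread it over the other wall. The first and last steps are bounded by \eqref{eq:wall}. The middle step costs $m$ if done directly. When $m\le a_e$, the monotone coupling in the presence of $a_e\lambda_e$ does it at cost at most $2a_e(m/a_e)^p$. Now use the triangle inequality.

(ii) To raise $a_e$ by $m$, gather mass $m$ at the left endpoint and spread it over $e$, at cost $O(m)$. To lower $a_e$, reverse these steps.

(iii) There are $k':=(1-1/L)^hk\ge k/2$ light edges. For $x$ on a row, let $g(x)$ be the length of the light part of that row to the left of $x$. All rows of a block of level $l$ contain the same number of light edges, namely $0$ or $(L-1)^{h-l}$. Hence $g$ extends to a function that is constant on each wall. Its integrals against the two measures differ by $\sum_e(g(e^+)-g(e^-))=k'$.

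The function $g$ is $1$-Lipschitz on the support. Indeed, $0\le g\le L^h$, and two points at distance less than $L^h$ can be moved vertically along walls to a common row. If neither $x$ nor $y$ is interior to a light edge, then $g(y)-g(x)$ is an integer, and so it is at most $|x-y|^p$. The remaining pairs have mass at most $2k'$ in any coupling, and satisfy $g(y)-g(x)\le\frac14+4|x-y|^p$. Thus $k'\le k'/2+4W_p^p$.
\end{proof}

\subsubsection*{Spectral measures}
Let $\Phi$ be as in Proposition~\ref{prop:core}, and put $F:=\Coh(\sqrt{D/k}\,\Phi)$. This map takes unit vectors as values, and by \eqref{eq:coh},
\begin{equation}\label{eq:F}
\|F(\mu)-F(\nu)\|^2=2-2e^{-D\|\Phi(\mu)-\Phi(\nu)\|^2/(2k)}\le\frac DkW_p^p(\mu,\nu).
\end{equation}
Let $\psi(b)$ be proportional to $(T-|b|)_+$, with unit norm in $L^2(Z)$. Integration in polar coordinates gives $\|\nabla\psi\|_2\lesssim k/T$, so
\begin{equation}\label{eq:window}
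\|\psi(\cdot+\partial f)-\psi\|_2\lesssim k^2\|f\|_\infty/T\le\|f\|_\infty/k^2.
\end{equation}
Set $\Psi_\omega(b):=\psi(b)F(\mu_{\omega,b})$, extended by zero outside $Z_T$. By Plancherel's theorem, $\pi_\omega(\phi):=\|\widehat\Psi_\omega(\phi)\|^2$ is a probability density on $Z$, and
\begin{multline}\label{eq:planch}
\int|1-e^{\mathrm i\langle\phi,\partial f\rangle}|^2\pi_\omega(\phi)\,d\phi=\|\psi(\cdot+\partial f)-\psi\|_2^2\\
+\int\psi(b)\psi(b+\partial f)\|F(\mu_{\omega,b+\partial f})-F(\mu_{\omega,b})\|^2db.
\end{multline}
For a nonempty set $\Gamma$ of edges, define the normalized drop
\[
t_\Gamma(\phi):=\frac k{|\Gamma|}\sum_{e\in\Gamma}(\phi_{e^+}-\phi_{e^-}).
\]
The sum along a row of a block telescopes to a value that does not depend on the row. Consequently,
\begin{equation}\label{eq:arm}
t_v=\frac1L\sum_{v'\in\alpha}t_{v'}\qquad\text{for every block $v$ and every arm $\alpha$ of $v$},
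\end{equation}
where $v'$ ranges over the $L$ blocks of $\alpha$.

\begin{lem}\label{lem:spectral}
\begin{enumerate}[(i)]
\item If $\omega'$ is obtained from $\omega$ by moving one mark of level $l$ within its arm, then $\|\sqrt{\pi_\omega}-\sqrt{\pi_{\omega'}}\|_2^2\lesssim DM^l/N_l$.
\item If $\kappa\ge k/(|\Gamma|\min_{e\in\Gamma}a_e)$ and $x>0$, then
\[
\int\min\{1,t_\Gamma^2/x^2\}\,\pi_\omega\lesssim\frac Dx\min\{1,\kappa/x\}^{p-1}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) The left side is at most $\|\Psi_\omega-\Psi_{\omega'}\|_2^2$. Moving the mark changes $a_e$ on at most $2k/N_l$ edges, and by at most $M^l$, because edges with $a_e>M^l$ are unaffected. Apply \eqref{eq:F} and Lemma~\ref{lem:transport}(ii).

(ii) We claim that \eqref{eq:planch} is $O(D\cost(f)/k)$ for every $f$. If $\|f\|_\infty>k$, this is trivial, since $\cost(f)\ge k$. Otherwise $\cost(f)\ge\|f\|_\infty^2/k$, and the claim follows from \eqref{eq:F}, \eqref{eq:window}, and Lemma~\ref{lem:transport}(i). Take $f=sk\one_\Gamma/|\Gamma|$. Then $\langle\phi,\partial f\rangle=st_\Gamma$ and $\cost(f)\le sk\min\{1,s\kappa\}^{p-1}$. To conclude, average over $s\in[0,1/x]$, noting that the average of $|1-e^{\mathrm ist}|^2$ is $\gtrsim\min\{1,t^2/x^2\}$.
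\end{proof}

\subsection{Proof of Proposition~\ref{prop:core}}
Draw $\omega$ uniformly and then draw $\phi$ from $\pi_\omega$. Given $\omega$, draw independently of $\phi$ a chain of blocks $v_0\supset\dots\supset v_h$: the block $v_0$ has level $0$, the arm $\alpha_l$ is a uniform arm of $v_{l-1}$, and $v_l$ is the marked block of $\alpha_l$. Write $t_l:=t_{v_l}$, and note that $a_e\ge M^l$ on $v_l$. Define thresholds and \emph{jump events} by
\[
x_l:=\frac{N_l}{BM^l},\qquad\cJ_l:=\Big\{\max_{v\in\alpha_l}|t_v|>x_l\Big\}\quad(l\ge1),
\]
and let $\cJ_0$ be the sure event. Lemma~\ref{lem:spectral}(ii) gives $\mathbb P(\cJ_l)\lesssim DL/x_l$ for $l\ge1$, and this bound is trivial for $l=0$.

Suppose $\Gamma$ is determined by $\omega$ and the chain, and satisfies the hypothesis of Lemma~\ref{lem:spectral}(ii) with a deterministic $\kappa$. Integrating the tail bound shows that $t_\Gamma$ is integrable and that $\E|t_\Gamma|\one_{\cJ_l}\lesssim_pxDL/x_l+D(\kappa/x)^{p-1}$ for every $x>0$. Optimizing in $x$ gives
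\begin{equation}\label{eq:rare}
\E|t_\Gamma|\one_{\cJ_l}\lesssim_pDL(\kappa/x_l)^{1-1/p}.
\end{equation}

We track the sign of the most recent jump. Set $\epsilon_{-1}:=0$, and let $\epsilon_l:=\sgn t_l$ on $\cJ_l$ and $\epsilon_l:=\epsilon_{l-1}$ off $\cJ_l$. Put $m_l:=\E\,\epsilon_lt_l$. The next two steps show that $m_l$ essentially doubles with each level. Fix $1\le l\le h$.

\subsubsection*{The mean drop across a marked block vanishes}
Write $\epsilon_{l-1}=\sum_{j=0}^{l-1}(\epsilon_j-\epsilon_{j-1})$. The $j$th increment is bounded by $2\cdot\one_{\cJ_j}$ and is determined by $\phi$ and $v_0,\dots,v_j$. Given these and $\omega$, the conditional mean of $t_l$ is $t_\Gamma$, where $\Gamma$ is the union of the possible blocks $v_l$. This set has $k/(N_jL^{l-j})$ edges, each with $a_e\ge M^l$. We may therefore take $\kappa/x_j=B(L/M)^{l-j}\le L2^{-qh}$ in \eqref{eq:rare}, and we obtain
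\begin{equation}\label{eq:mean}
|\E\,\epsilon_{l-1}t_l|\lesssim_phDL^22^{-h}\lesssim2^{-h/4}.
\end{equation}

\subsubsection*{The typical drop does not see the mark}
Let $v'$ be a uniform block of $\alpha_l$, drawn independently, and set $G:=\epsilon_{l-1}t_{v'}\one_{\cJ_l^c}$. By \eqref{eq:arm},
\[
\E G=m_{l-1}-\E\,\epsilon_{l-1}t_{l-1}\one_{\cJ_l}=m_{l-1}+O_p(2^{-h/4}).
\]
Here we used \eqref{eq:rare} with $\Gamma=v_{l-1}$, for which $\kappa/x_l=BM/(Lw)\le2^{-qh}$.

Let $\omega'$ be $\omega$ with the mark of $\alpha_l$ moved to $v'$. The choice of $\alpha_l$ does not depend on its mark, so $(\omega',\alpha_l,v')$ has the same law as $(\omega,\alpha_l,v_l)$. Moreover, $G$ is a function of $\phi$ and $v'$ alone, since $v'$ determines all earlier blocks and arms. Hence
\[
\E\,\epsilon_{l-1}t_l\one_{\cJ_l^c}-\E G=\E\int G\,(\pi_{\omega'}-\pi_\omega).
\]
We have $|G|\le\min\{|t_{v'}|,x_l\}$, so Lemma~\ref{lem:spectral}(ii) gives $\int G^2(\pi_\omega+\pi_{\omega'})\lesssim Dx_l$. By Cauchy--Schwarz and Lemma~\ref{lem:spectral}(i), the last display is $O\big((DM^l/N_l)^{1/2}(Dx_l)^{1/2}\big)=O(D/\sqrt B)$. Therefore
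\begin{equation}\label{eq:bulk}
\E\,\epsilon_{l-1}t_l\one_{\cJ_l^c}=m_{l-1}+O_p(2^{-h/4}).
\end{equation}

\subsubsection*{Doubling}
Subtracting \eqref{eq:mean} from \eqref{eq:bulk} shows that $\E|t_l|\one_{\cJ_l}\ge m_{l-1}-O_p(2^{-h/4})$. Thus
\[
m_l=\E|t_l|\one_{\cJ_l}+\E\,\epsilon_{l-1}t_l\one_{\cJ_l^c}\ge2m_{l-1}-C_p2^{-h/4},
\]
and by induction $m_h\ge2^h(m_0-C_p2^{-h/4})$. In the other direction, \eqref{eq:mean} and \eqref{eq:rare} with $\kappa/x_h=B$ give
\[
m_h\le|\E\,\epsilon_{h-1}t_h|+2\E|t_h|\one_{\cJ_h}\lesssim_pDL\sqrt B=L2^{3h/4}.
\]
It follows that $\E|t_0|=m_0\lesssim_pL2^{-h/4}$, which is below $1/4$ for large $h$.

For $f\equiv1$ we have $\langle\phi,\partial f\rangle=t_0$. Since $|1-e^{\mathrm it}|^2\le2|t|$, the quantity \eqref{eq:planch} is at most $1/2$ for some $\omega$. By \eqref{eq:window}, $\int\psi(b)\psi(b+\partial f)\,db\ge1/2$. Hence there is $b$ with $b,b+\partial f\in Z_T$ and $\|F(\mu_{\omega,b+\partial f})-F(\mu_{\omega,b})\|^2\le1$. By \eqref{eq:F} and Lemma~\ref{lem:transport}(iii), this pair has the required properties. \qed

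\subsection{Proof of Theorem~\ref{thm:clouds}}
We restrict to a net and then extend, as in \cite{JR,AKR}. Rescale the grid to fill $[-1,1]^2$. Every measure on this square is within $O(n^{-1/4})$ of $\mathcal C_n$: move it to a subgrid with about $\sqrt n$ points and round the masses to multiples of $1/n$. Set $\varrho:=n^{-1/8}$ and $s:=\varrho\exp(-c_p\sqrt{\log(1/\varrho)})$. For large $n$, a maximal $s$-separated set $\mathcal N\subseteq\mathcal C_n$ is then $2s$-dense in $\cP([-1,1]^2)$.

Let $f:\mathcal C_n\to L^1$ be $1$-Lipschitz. By Schoenberg's theorem, there is a map $\Phi$ from $\mathcal N$ to a finite-dimensional Euclidean space with
\[
\|\Phi(\mu)-\Phi(\nu)\|^2=s^{p-1}\|f(\mu)-f(\nu)\|_1\le W_p^p(\mu,\nu).
\]
We extend $\Phi$ while preserving this upper bound. For a multiple $n'$ of $n$, regard $\Phi$ as a function on those tuples in $(\R^2)^{n'}$ whose empirical measure lies in $\mathcal N$. It is $1$-Lipschitz for the Hilbertian metric $(\frac1{n'}\sum_i|x_i-y_i|^p)^{1/2}$. Kirszbraun's theorem extends it to a $1$-Lipschitz map on all tuples, and averaging over permutations gives an extension to all $n'$-point clouds. Taking $n'=j!\,n$, passing to a diagonal subsequence, and using density, we obtain a Hilbertian surrogate on $\cP([-1,1]^2)$.

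Theorem~\ref{thm:lower} provides a pair with $W_p\ge\varrho$ and $S\le s$. Replacing it by nearest points $\mu,\nu\in\mathcal N$ gives $W_p(\mu,\nu)\ge\varrho-4s$ and $\|\Phi(\mu)-\Phi(\nu)\|\le5s^{p/2}$. Then $\|f(\mu)-f(\nu)\|_1\le25s$, so the distortion of $f$ is at least $\varrho/(50s)$. This proves the theorem with a smaller $c_p$. \qed

\section{A nearly optimal surrogate}\label{sec:upper}

We first check that Theorem~\ref{thm:general} implies Theorem~\ref{thm:upper}. Let $X$ be $B_1$ with the metric $(|x-y|/2)^{p/2}$. Its quadratic Wasserstein distance is $W:=(W_p/2)^{p/2}$, and $H\lesssim d\log(2/\delta)$. Let $\Phi_m$ be the map given by Theorem~\ref{thm:general} for $\delta=2^{-m}$, translated to vanish at a fixed measure, and take $\Phi:=\bigoplus_m\Phi_m/(2m)$. For a given pair, use the summand with $\delta\asymp c_dW^2$. If $c_d$ is small, the additive error is at most $W/2$, and the claim follows.

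To prove Theorem~\ref{thm:general}, we route $\nu-\mu$ through a network whose lengths and capacities depend on $\mu$. The flow on an edge is recorded in the phase of a vector whose squared norm is the capacity of that edge. We lower the capacities in rounds. If no round registers a large change, then the flow nearly fits within the capacities, and we show that $W_2(\mu,\nu)$ is small. The routing is modeled on oblivious routing \cite{Rac}, the potential in Lemma~\ref{lem:metrics} is inspired by hop-constrained expander decompositions \cite{HRG}, and the number of rounds is balanced as in \cite{OR}.

\subsection{Setting}
We may assume $\delta=2^{-m}$. Embed $X$ isometrically in a Banach space with norm $|\cdot|$, and let $Y$ be the union of all segments with endpoints in $X$. Let $V$ be a maximal $\delta/2$-separated subset of $Y$, so that $n:=|V|\lesssim N^2/\delta$, and fix $o\in V$. Set
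\begin{gather*}
L:=4\lceil\log_2(2n/\delta)\rceil,\qquad q:=\Big\lceil\sqrt{\log_2(L/\delta)\log_2L}\Big\rceil,\qquad\beta:=2^q,\\
J:=2m+3,\qquad I:=\lceil J/(q-1)\rceil.
\end{gather*}
In this section $K$ denotes any quantity bounded by $L^C$, and $D$ any quantity bounded by $\beta^C$, with $C$ universal. We have $\beta\ge16$, $I,J\le L\lesssim H$, and $K^I\le D$. It suffices to find a $D$-Lipschitz map $\Phi$ with $W_2(\mu,\nu)\le D(\|\Phi(\mu)-\Phi(\nu)\|+\delta)$. By density, we need only consider finitely supported measures.

All objects below are functions of $\mu\in\cP(Y)$. A dot denotes the derivative along a path $\mu_t=\sum_\alpha m_\alpha\delta_{x_\alpha(t)}$, where the $x_\alpha$ are affine with endpoints in $X$ and $\sum_\alpha m_\alpha|\dot x_\alpha|^2\le1$. A bound $\|\dot\Phi\|\le D$ along all such paths makes $\Phi$ $D$-Lipschitz on $\cP(X)$. The functions we differentiate are Lipschitz in $t$, and statements about derivatives hold for almost every $t$. In particular, a derivative vanishes where the function does.

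For a nonnegative vector $c$, write $\cI[c]:=\sum_z(\frac d{dt}\sqrt{c_z})^2$. Merging coordinates by addition increases neither $\cI[c]$ nor $\|\sqrt c-\sqrt{c'}\|_2$. For scalars, $\cI[cc']\le2c\,\cI[c']+2c'\,\cI[c]$. For $u\in[0,1]^V$ with $\max u\ge\frac12$, define the probability vector $\mathsf P(u):=u^L/\|u\|_L^L$. Differentiation and H\"older's inequality give
\begin{equation}\label{eq:P}
\cI[\mathsf P(u)]\le\tfrac{L^2}4\|u\|_L^{-L}\sum_vu_v^{L-2}\dot u_v^2\le K\|\dot u\|_\infty^2.
\end{equation}
A \emph{flow} is a real function $f$ on the \emph{edges} $e=(x,y)\in V^2$, and $\partial f:=\sum f(x,y)(\delta_y-\delta_x)$. Kernels act on the right, and $p(x)$ denotes the row $p(x,\cdot)$.

\subsubsection*{Cells}
Let $\rho_k:=2^k\delta$ for $0\le k\le m$. For $x\in Y$, put $\kappa_k(x):=\mathsf P((1-|x-\cdot|/\rho_k)_+)$ if $k<m$, and $\kappa_m(x):=\delta_o$. A \emph{cell} is a triple $Q=(k,v,v')$, with $k<m$, for which $h_Q(x):=\kappa_k(x,v)\kappa_{k+1}(x,v')$ is not identically zero. Write $\rho_Q:=\rho_k$ and $a_Q:=\int h_Q\,d\mu$. We identify $Q$ with the unit flow on $(v',v)$, so that
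\begin{equation}\label{eq:tele}
\sum_Qh_Q(x)\,\partial Q=\kappa_0(x)-\delta_o.
\end{equation}
Let $\gamma_k(x)$ be the probability vector on $V$ proportional to $e^{-|x-v|/\rho_k}$. Set $w_{k,v}:=\rho_k^2\int\gamma_k(x,v)\,d\mu(x)>0$. By \eqref{eq:P} and the rules for $\cI$,
\begin{equation}\label{eq:data}
\cI[w]+\sum_Q\rho_Q^2\,\cI[a_Q]\le K.
\end{equation}

\subsubsection*{Metrics}
For $\theta=(\theta_{k,v})$ with entries in $[0,1]$, put $\|\theta\|_w^2:=\sum w_{k,v}\theta_{k,v}^2$ and
\[
s^\theta_k(x):=\delta+\sum_{l=k}^m\rho_l\sum_v\gamma_l(x,v)\theta_{l,v},\qquad t^\theta_Q:=s_k^\theta(v)/\rho_k\quad\text{for }Q=(k,v,v').
\]
Let $d^\theta$ be the shortest-path metric on $V$ for the edge lengths $|x-y|(s^\theta_0(x)+s^\theta_0(y)+|x-y|)$. It is concave and nondecreasing in $\theta$, and its nonzero values lie in $[\delta^2,5]$. Since $\gamma_l(x)\le e^{2|x-y|/\rho_l}\gamma_l(y)$, we have
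\begin{equation}\label{eq:slope}
s_k^\theta(x)\le e^{2|x-y|/\rho_k}s^\theta_k(y),\qquad s^\theta_{k+1}\le s^\theta_k\le s^\theta_{k+1}+\rho_k.
\end{equation}
If $h_Q(x)>0$, then $|x-v|\le\rho_Q$ and $|v-v'|\le3\rho_Q$. Hence
\begin{equation}\label{eq:cell}
d^\theta(v,v')\lesssim\rho_Q^2\ \text{ if }t_Q^\theta\le16,\qquad\sum_Q\rho_Q^2a_Q(t_Q^\theta-t_Q^{\theta'})^2\le K\|\theta-\theta'\|_w^2.
\end{equation}
The first bound follows from \eqref{eq:slope}. The second follows from Cauchy--Schwarz and $\gamma_l(v)\le e^2\gamma_l(x)$ for $l\ge k$.

\subsection{Lengths and capacities adapted to $\mu$}
Let $r_j:=2^j\delta^2$ for $0\le j\le J$, and $u^\theta_{jx}:=(1-d^\theta(x,\cdot)/r_j)_+$. Given $1=\theta^0\ge\theta^1\ge\dots\ge\theta^I\ge0$, abbreviate $d_i:=d^{\theta^i}$ and $t^i_Q:=t_Q^{\theta^i}$, and define
\[
p_{ij}(x):=\mathsf P(u_{jx}^{\theta^i})\ \ (j<J),\qquad p_{iJ}(x):=\delta_o,\qquad T_i:=\sum_Q\rho_Q^2a_Q\min\{1,t_Q^i\}^2(\delta_v+\delta_{v'}).
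\]
The kernel $p_{ij}$ moves points by at most $r_j$ in the metric $d_i$.

\begin{lem}\label{lem:metrics}
Let $\pi_0:=T_0$. One can choose $\theta^i$ and measures $\pi_i$ on $V$, for $1\le i\le I$, as functions of $\mu$ so that:
\begin{enumerate}[(a)]
\item $\pi_i\ge\delta^2/n$, $\ \pi_{i-1}\le\beta\pi_i$, and $T_i+\sum_j\pi_ip_{ij}\le K\pi_i$;
\item $\cI[\pi_i]+\|\dot\theta^i\|_w^2+\sum_{j,x}\pi_i(x)\cI[p_{ij}(x)]\le K$;
\item $\pi_i(V)\le K$ and $\pi_I(V)\le K\delta^2$;
\item $\sum_{j,x,y}r_j^{-1}\pi_i(x)p_{ij}(x,y)(d^\theta(x,y)-r_j)_+\le K\|\theta\|_w^2$ for every $\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
For arbitrary nonnegative $\pi_1,\dots,\pi_I$, let $(\theta^i)$ be the unique minimizer, among nonincreasing sequences, of
\begin{equation}\label{eq:program}
\sum_{i=1}^I\Big(\|\theta^i\|_w^2+\sum_{j<J}\sum_x\pi_i(x)\|u_{jx}^{\theta^i}\|_L^2\Big).
\end{equation}
This has the form $\sum_\iota\alpha_\iota F_\iota^2$, where each $\alpha_\iota$ is an entry of $w$ or $\pi$, and each $F_\iota$ is a fixed convex function with values in $[0,2]$.

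We first show that the minimizer is stable. Take two sets of data, with weights $\alpha,\alpha'$, and write $\Delta$ for differences between the associated quantities. Let $\varphi_\iota:[0,1]\to\R$ be the restriction of $F_\iota^2$ to the segment between the minimizers, and set
\[
B_\iota:=\varphi_\iota(1)-\varphi_\iota(0)-\varphi_\iota'(0),\qquad B_\iota':=\varphi_\iota'(1)-\varphi_\iota(1)+\varphi_\iota(0).
\]
Both are at least $(\Delta F_\iota)^2$, by convexity of $F_\iota$. Optimality gives $\sum\alpha_\iota\varphi'_\iota(0)\ge0\ge\sum\alpha'_\iota\varphi_\iota'(1)$, so
\[
\Sigma:=\sum(\alpha_\iota B_\iota+\alpha_\iota'B_\iota')\le4\sum|\Delta\alpha_\iota||\Delta F_\iota|\le4\|\Delta\sqrt\alpha\|_2\sqrt{2\Sigma}.
\]
Thus $\Sigma\le32\|\Delta\sqrt\alpha\|_2^2$. For $\iota=(i,j,x)$, let $u$ interpolate linearly between the two vectors $u^{\theta^i}_{jx}$. Then $\varphi_\iota\le\|u\|_L^2$, with equality at both ends. Moreover, $\|u\|_L\ge1$ and $(\|u\|_L^2)''\ge2\|u\|_L^{2-L}\sum u_v^{L-2}(u_v')^2$. Comparing with \eqref{eq:P} gives $\|\Delta\sqrt{p_{ij}(x)}\|_2^2\le L^2(B_\iota+B'_\iota)$. Therefore
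\begin{equation}\label{eq:stable}
\sum_i\|\Delta\theta^i\|_w^2+\sum_{i,j,x}(\pi_i\wedge\pi_i')(x)\big\|\Delta\sqrt{p_{ij}(x)}\big\|_2^2\le K\big(\|\Delta\sqrt w\|_2^2+\|\Delta\sqrt\pi\|_2^2\big).
\end{equation}

Next, consider the map $\pi\mapsto\pi^*$ given by
\[
\pi_i^*:=\delta^2/n+\pi_{i-1}/\beta+\eta\Big(T_i+\sum_j\pi_ip_{ij}\Big).
\]
By \eqref{eq:cell} and \eqref{eq:stable}, for $\eta\le1$,
\[
\|\Delta\sqrt{\pi^*}\|_2^2\le(\beta^{-1}+\eta K)\|\Delta\sqrt\pi\|_2^2+K\Big(\|\Delta\sqrt w\|_2^2+\sum_Q\rho_Q^2(\Delta\sqrt{a_Q})^2\Big),
\]
where $K$ does not depend on $\eta$. Take $\eta=L^{-C}$ with $C$ large. For fixed $\mu$ the map is then a contraction in $\sqrt\pi$, and we let $\pi$ be its fixed point. This gives (a). The last display, \eqref{eq:stable}, and \eqref{eq:data} give (b).

For (c), let $M_i:=\sum_{l\ge i}\pi_l(V)$. Replacing $\theta^i,\dots,\theta^I$ by zero in \eqref{eq:program} shows that $\sum_{l\ge i}\|\theta^l\|_w^2\le4JM_i$. By \eqref{eq:cell} with $\theta'=0$, we get $\sum_{l\ge i}T_l(V)\le K(M_i+\delta^2)$, again with $K$ independent of $\eta$. Summing the fixed-point equations yields $M_i\le2M_{i-1}/\beta+K\delta^2$. Since $M_0\le1+M_1$ and $(2/\beta)^I\le\delta^2$, (c) follows.

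For (d), replace every $\theta^i$ by $\theta^i+\epsilon(\theta-\theta^i)_+$, which preserves their order. By concavity and monotonicity, $d_i$ increases by at least $\epsilon(d^\theta-d_i)_+$. To first order, $\|\theta^i\|_w^2$ increases by at most $\epsilon\|\theta\|_w^2$. The gradient of $\|u\|_L^2$ at $u_{jx}^{\theta^i}$ is at least $p_{ij}(x)$ entrywise. Letting $\epsilon\to0$ and using minimality proves (d); the terms with $j=J$ vanish because $r_J=8$.
\end{proof}

\subsection{Routing}
Fix a round $i\ge1$, and drop it from the notation where possible. Put $\ell_j(e):=r_j+d_i(e)$. The \emph{load} of a nonnegative flow $c$ is the measure $\Lambda_jc:=\sum c(x,y)\ell_j(x,y)(\delta_x+\delta_y)$.

For $1\le j\le J$, let $\bar\jmath$ be the largest multiple of $q$ strictly below $j$. Define $P_0:=\mathrm{Id}$, $P_j:=P_{\bar\jmath}\,p_j$, and
\[
\Pi_j(x):=\begin{cases}\delta_x\otimes p_j(x)&\text{if }j=\bar\jmath+1,\\p_{j-1}(x)\otimes p_j(x)&\text{otherwise,}\end{cases}\qquad c_{ij}:=\frac{\pi_i\Pi_j}{r_j}.
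\]
If $\sigma$ has total mass zero, the flow $\sigma P_{\bar\jmath}\Pi_j$ has marginals $\sigma P_{j-1}$ and $\sigma P_j$, and $\sigma P_J=0$. Hence
\begin{equation}\label{eq:reproduce}
\sum_j\partial(\sigma P_{\bar\jmath}\Pi_j)=-\sigma.
\end{equation}
The flows $c_{ij}$ are our capacities. On their support $\ell_j\le3r_j$. Lemma~\ref{lem:metrics} and the triangle inequality give
\begin{equation}\label{eq:cap}
\Lambda_jc_{ij}\le K\pi_i,\qquad r_j\cI[c_{ij}]\le K,\qquad\sum_ec_{ij}(e)(d^\theta(e)-2r_j)_+\le K\|\theta\|_w^2.
\end{equation}

We use four matrices acting on flows. Their rows at $e=(x,x')$ are
\begin{align*}
G_j(e)&:=\Pi_j(x')-\Pi_j(x),&A_j(e)&:=\delta_x\otimes(p_j(x')-p_j(x)),\\
G_j^\circ(e)&:=\Pi_j(x'),&A_j^\circ(e)&:=\delta_{x'}\otimes p_j(x').
\end{align*}
Thus $fG_j=(\partial f)\Pi_j$ and $\partial(fA_j)=(\partial f)p_j$. The \emph{input scale} is $j':=\bar\jmath$ for $G_j,A_j$, and $j':=j$ for $G^\circ_j,A^\circ_j$. The point of the next lemma is that (i) contains no factor $\beta$.

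\begin{lem}\label{lem:matrix}
Each of these matrices can be written as $M^+-M^-$ with $M^\pm\ge0$ so that the following hold, where $|M|:=M^++M^-$ and $c\ge0$ is any flow with $\Lambda_{j'}c\le B\pi_i$:
\begin{enumerate}[(i)]
\item $\sum_{e'}|M|(e,e')\ell_j(e')\le K\ell_{j'}(e)$ and $\Lambda_j(c|M|)\le KB\pi_i$;
\item $c|M|\le2\beta Bc_{ij}$ for $M=G_j$ and $M=G_j^\circ$;
\item $\sum_{e,e'}c(e)\ell_j(e')\cI[M^\pm(e,e')]\le K\beta^2B$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose $d_i(x,x')\le\epsilon r_j$ with $\epsilon\le2/L$. The entries of $u=u_{jx}$ and $u'=u_{jx'}$ then satisfy $|u'^L-u^L|\lesssim L\epsilon(u^L+2^{-L})$. The two normalizing sums are at least $1$, so they agree up to a factor $1+O(L\epsilon)$. Thus
\begin{equation}\label{eq:harnack}
|p_j(x',y)-p_j(x,y)|\lesssim L\epsilon\,(p_j(x,y)+2^{-L}).
\end{equation}

Write the row $M(e)$ as the difference $\xi'-\xi$ of product measures shown in its definition, with $\xi=0$ for $G_j^\circ$ and $A_j^\circ$. Let $\epsilon:=\min\{1,\ell_{j'}(e)/r_j\}\ge1/\beta$. Then $|\xi'-\xi|\le K\epsilon(\xi+\xi'+2^{-L})$. This is trivial if $\epsilon>1/L$, which covers all cases with $j\le j'+1$, and otherwise it follows from \eqref{eq:harnack}. Set
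\[
M^\pm(e):=(\xi'-\xi)_\pm+(\xi+\xi')/\beta.
\]
On the support of this row, $\ell_j(e')\le3r_j+d_i(e)$. Therefore
\[
|M|(e,e')\ell_j(e')\le K\ell_{j'}(e)\big(\xi(e')+\xi'(e')+2^{-L}\big).
\]
Since $2^{-L}\le(\delta/n)^4$, (i) follows from Lemma~\ref{lem:metrics}(a) and (c). Part (ii) follows from $|M|(e)\le2(\xi+\xi')$ and $\ell_{j'}\ge r_j/\beta$. For (iii), note that $\ell_j(e')\le3\beta\ell_{j'}(e)$ on the support, and that $\cI[M^\pm(e)]\lesssim\beta(\cI[\xi]+\cI[\xi'])$. Now apply Lemma~\ref{lem:metrics}(b).
\end{proof}

The matrix $R_j:=A_qA_{2q}\cdots A_{\bar\jmath}\,G_j$ satisfies $fR_j=(\partial f)P_{\bar\jmath}\Pi_j$ and has at most $I$ factors. Let $|R_j|$ be the product of the corresponding matrices $|M|$. Lemma~\ref{lem:matrix} gives
\begin{equation}\label{eq:R}
\sum_{e'}|R_j|(e,e')\,r_j\le D\ell_0(e),\qquad\Lambda_0c\le B\pi_i\ \Longrightarrow\ c|R_j|\le DBc_{ij}.
\end{equation}

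\subsubsection*{The flows to be recorded}
Let $\chi_Q^i:=\cos^2(\frac\pi2\min\{1,(t_Q^i-1)_+\})$. This equals $1$ for $t_Q^i\le1$ and $0$ for $t_Q^i\ge2$; in particular, $\chi^0=0$. For a vector $z=(z_Q)$, define
\[
\sigma_i:=\sum_Q\chi_Q^iz_Q\,\partial Q,\qquad f_{ij}:=\sigma_iP_{\bar\jmath}\Pi_j,\qquad b_{i0}:=\sum_Q(\chi^i_Q-\chi_Q^{i-1})z_Q\,Q,
\]
with $f_{0j}=0$. These are linear in $z$, with coefficients depending on $\mu$. We will take either $z=\dot a$ or $z=a(\nu)-a(\mu)$.

The flows of round $i$ can be computed from those of round $i-1$. Define recursively
\begin{equation}\label{eq:bridge}
y_{ij}:=b_{i\bar\jmath}-\sum_{\bar\jmath<l\le j}f_{i-1,l},\qquad b_{ij}:=y_{ij}A_j+f_{i-1,j}A_j^\circ\quad\text{if }q\mid j.
\end{equation}
Let $P'_j$ be the kernels of round $i-1$. The second marginal of $f_{i-1,j}$ is $\sigma_{i-1}P_j'$. By induction, $\partial b_{ij}=\sigma_iP_j-\sigma_{i-1}P'_j$ and $\partial y_{ij}=\sigma_iP_{\bar\jmath}-\sigma_{i-1}P_j'$. Hence
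\begin{equation}\label{eq:recursion}
f_{ij}=y_{ij}G_j+f_{i-1,j}G_j^\circ.
\end{equation}
Unrolling \eqref{eq:bridge} expresses $f_{ij}$ through $b_{i0}$ and the $f_{i-1,l}$ with $l\le j$. Each $f_{i-1,l}$ occurs at most twice, multiplied by at most $2+(j-l)/q$ matrices. The first has input scale at most $l$, consecutive scales match, and the last is $G_j$ or $G^\circ_j$.

\begin{lem}\label{lem:tangent}
For $z=\dot a$, we have $\sum_er_jf_{ij}(e)^2/c_{ij}(e)\le D$.
\end{lem}

\begin{proof}
Call $Q$ \emph{critical} if $e^{-4}\le t^i_Q\le16$. Consider one particle $x$ of the path. Let $k^*$ be the least $k$ with $s_k^{\theta^i}(x)\le e^{-2}\rho_k$, or $m$ if there is none. Then $k^*\ge1$. We split $\sum_Q\chi_Q^i\dot h_Q(x)\partial Q$ by scale and use \eqref{eq:slope}. For $k<k^*$, only critical cells contribute. For $k\ge k^*$, all cells with $h_Q(x)>0$ have $\chi^i_Q=1$, so these terms telescope to
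\[
\dot\kappa_{k^*}(x)=-\sum_{Q=(k^*-1,v,v')}\kappa_{k^*-1}(x,v)\,\dot\kappa_{k^*}(x,v')\,\partial Q.
\]
This vanishes if $k^*=m$, and otherwise involves only critical cells. By \eqref{eq:P}, the particle therefore contributes $\sum\zeta_Q(x)\partial Q$, summed over critical cells, with $\sum\rho_Q^2\zeta_Q(x)^2/h_Q(x)\le K|\dot x|^2$. Summing over particles and using Cauchy--Schwarz gives $\sigma_i=\partial\zeta$, where $\zeta=\sum\zeta_QQ$ is carried by critical cells and $\sum\rho_Q^2\zeta_Q^2/a_Q\le K$.

Let $c:=\sum a_QQ$, summed over critical cells. By \eqref{eq:cell}, these cells have $\ell_0(Q)\lesssim\rho_Q^2$, so $\Lambda_0c\lesssim T_i\le K\pi_i$. Since $f_{ij}=\zeta R_j$, Cauchy--Schwarz gives
\[
f_{ij}(e)^2\le(c|R_j|)(e)\sum_Q|R_j|(Q,e)\,\zeta_Q^2/a_Q.
\]
Now apply both parts of \eqref{eq:R}.
\end{proof}

\subsection{Recording flows as phases}
Fix a pair $\mu,\nu$, and write $\Delta g:=g(\nu)-g(\mu)$. Coefficients written without an argument are evaluated at $\mu$. For a map $g$ into a complex Hilbert space, define
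\[
\omega[g]:=\im\langle g,\dot g\rangle,\qquad\Omega[g]:=\im\langle g(\mu),g(\nu)\rangle.
\]
Both add under direct sums, and both change sign when $g$ is replaced by its copy $\bar g$ in the conjugate space. For a real function $\alpha$, we have $\omega[\alpha g]=\alpha^2\omega[g]$ and
\begin{equation}\label{eq:scalar}
|\Omega[\alpha g]-\alpha^2\Omega[g]|=|\im\langle\alpha\Delta g,\Delta(\alpha g)\rangle|\le\alpha^2\|\Delta g\|^2+\|\Delta(\alpha g)\|^2.
\end{equation}
The left side vanishes if $\alpha g$ vanishes at $\mu$. The next lemma shrinks a vector without changing $\omega$.

\begin{lem}\label{lem:compress}
Suppose $\|\tilde g\|^2\le Bc$ everywhere, for a constant $B\ge1$. Let $g:=\sqrt c\,\Coh(\tilde g/\sqrt c)$, with $g=0$ where $c=0$. Then $\|g\|^2=c$, $\omega[g]=\omega[\tilde g]$, and
\[
\|\dot g\|^2\le2\|\dot{\tilde g}\|^2+3B\,\cI[c]+\omega[\tilde g]^2/c,\qquad|\Omega[g]-\Omega[\tilde g]|\le4B^2\big(\|\Delta g\|^2+\|\Delta\tilde g\|^2\big).
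\]
\end{lem}

\begin{proof}
Write $\tilde g=\sqrt c\,v$ with $\|v\|^2\le B$. By \eqref{eq:coh}, $\omega[\Coh(v)]=\omega[v]$ and $\|\frac d{dt}\Coh(v)\|^2=\|\dot v\|^2+\omega[v]^2$. Since $\sqrt c\,\dot v=\dot{\tilde g}-v\frac d{dt}\sqrt c$, all claims but the last follow. For the last, let $\vartheta:=\Omega[v]$, so that $|\vartheta|\le\sqrt B\|\Delta v\|$. Then
\[
|\Omega[g]-\Omega[\tilde g]|=\sqrt{c(\mu)c(\nu)}\,\big|e^{-\|\Delta v\|^2/2}\sin\vartheta-\vartheta\big|\le2B\sqrt{c(\mu)c(\nu)}\,\|\Delta v\|^2.
\]
Both $\sqrt{c(\mu)}\|\Delta v\|$ and $\sqrt{c(\nu)}\|\Delta v\|$ are at most $\|\Delta\tilde g\|+\sqrt B|\Delta\sqrt c|$, and $|\Delta\sqrt c|\le\|\Delta g\|$.
\end{proof}

A family $g=(g_e)$ is a \emph{lift} of a flow $f$ if $\omega[g_e]=f(e)$ when $z=\dot a$. Its \emph{size} is the flow $(\|g_e\|^2)_e$. Sums and negatives of flows are lifted by direct sums and conjugates. A product $fM$ is lifted by
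\[
(gM)_{e'}:=\bigoplus_e\Big(\sqrt{M^+(e,e')}\,g_e\oplus\sqrt{M^-(e,e')}\,\bar g_e\Big).
\]
If $g$ has size $c$, then $gM$ has size $c|M|$. If moreover $\Lambda_{j'}c\le B\pi_i$, Lemma~\ref{lem:matrix} gives
\begin{equation}\label{eq:energy}
\sum_{e'}\ell_j(e')\big\|\tfrac d{dt}(gM)_{e'}\big\|^2\le K\sum_e\ell_{j'}(e)\|\dot g_e\|^2+K\beta^2B.
\end{equation}

We start from the scalars $g_Q:=\sqrt{a_Q}\,e^{\mathrm i\log a_Q}$, taken to be $0$ where $a_Q=0$. They satisfy
\[
\omega[g_Q]=\dot a_Q,\qquad|\dot g_Q|^2=5\,\cI[a_Q],\qquad|\Omega[g_Q]-\Delta a_Q|\lesssim(\Delta\sqrt{a_Q})^2,
\]
the last because $|\sin2y-2\sinh y|\lesssim\cosh y-1$. Lift $b_{i0}$ by placing on the edge of each cell the vector
\[
\sqrt{\chi^i_Q(1-\chi_Q^{i-1})}\;g_Q\oplus\sqrt{\chi_Q^{i-1}(1-\chi_Q^i)}\;\bar g_Q.
\]
Its coefficients are Lipschitz in $(t^i_Q,t_Q^{i-1})$, and they vanish unless $t_Q^i<2$ and $t_Q^{i-1}>1$. For such cells $\ell_0(Q)\lesssim\rho_Q^2$. Hence the size of this lift has load at most $CT_{i-1}\le K\beta\pi_i$. Its energy $\sum_e\ell_0(e)\|\dot g_e\|^2$ is at most $K$, by \eqref{eq:data}, \eqref{eq:cell}, and Lemma~\ref{lem:metrics}(b).

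We now construct lifts $g_{ij}$ of $f_{ij}$ of size $c_{ij}$, starting from $g_{0j}=0$. Since $d_i\le d_{i-1}$, \eqref{eq:cap} shows that the lifts of round $i-1$ have load at most $K\beta\pi_i$ in round $i$. Following \eqref{eq:bridge} and \eqref{eq:recursion} produces a lift $\tilde g_{ij}$ of $f_{ij}$. By Lemma~\ref{lem:matrix}, all intermediate loads are at most $D\pi_i$, and $\tilde g_{ij}$ has size at most $Dc_{ij}$. Applying Lemma~\ref{lem:compress} on each edge, with $c=c_{ij}(e)$, defines $g_{ij}$. Because the sizes are reset in every round, these constants do not depend on $i$. Finally, set
\[
\Phi:=\bigoplus_Q\rho_Qg_Q\oplus\bigoplus_{i,j}\sqrt{r_j}\,(\tilde g_{ij}\oplus g_{ij}),
\]
regarded as a map into a real Hilbert space.

\begin{lem}\label{lem:Phi}
We have $\|\dot\Phi\|\le D$. Moreover, for $z=\Delta a$,
\begin{equation}\label{eq:fit}
\sum_{i,j,e}r_j\big(|f_{ij}(e)|-c_{ij}(e)\big)_+\le D\|\Delta\Phi\|^2.
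\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal E_{ij}:=r_j(\|\dot g_{ij}\|^2+\|\dot{\tilde g}_{ij}\|^2)$. Apply \eqref{eq:energy} to each factor in the unrolled form of \eqref{eq:recursion}. Then apply Lemma~\ref{lem:compress}, bounding its last two terms by \eqref{eq:cap} and Lemma~\ref{lem:tangent}. For fixed $D$ and $K\ge2J$, we obtain
\begin{equation}\label{eq:induction}
\mathcal E_{ij}\le D+\sum_{l\le j}K^{2+(j-l)/q}\,\mathcal E_{i-1,l}.
\end{equation}
By induction, $\mathcal E_{ij}\le DK^{3i+j/q}\le DK^{4I}$. Together with \eqref{eq:data}, this proves the first claim.

Now take $z=\Delta a$ and let $\mathcal D_{ij}:=r_j\sum_e|\Omega[g_{ij,e}]-f_{ij}(e)|$. Only edges with $c_{ij}(e)>0$ contribute. Each $\tilde g_{ij,e}$ is a direct sum of real multiples of the vectors $g_Q$ and $g_{i-1,l,e'}$ and their conjugates. The squared multipliers, with the appropriate signs, add up to the coefficients in the unrolled form of \eqref{eq:recursion}. Apply \eqref{eq:scalar} to each summand, sum using Lemma~\ref{lem:matrix}(i), and apply Lemma~\ref{lem:compress}. This shows that $\mathcal D_{ij}$ also satisfies \eqref{eq:induction}, with $D\|\Delta\Phi\|^2$ in place of $D$. Thus $\mathcal D_{ij}\le D\|\Delta\Phi\|^2$. Since $|\Omega[g]|\le\|g(\mu)\|^2+\|\Delta g\|^2$, \eqref{eq:fit} follows.
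\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}
Let $W:=W_2(\mu,\nu)$ and $E:=\|\Delta\Phi\|+\delta$. It remains to prove $W\le DE$, and we may assume $W>E$.

\subsubsection*{A test function}
By Kantorovich duality, there is a continuous $\psi$ on $Y$ such that $\psi^c(y):=\min_u(\psi(u)+|u-y|^2)$ equals $\psi(x)+|x-y|^2$ on the support $\Gamma$ of an optimal coupling. Define
\[
\phi(z):=\min_{u\in Y}\big(\psi(u)+4|z-u|^2\big),\qquad\tau(z):=\min_{(x,y)\in\Gamma}\big(2|z-x|^2+|z-y|^2\big)^{1/2}.
\]
Then $\psi^c\le\phi\le\psi$, so $\int\phi\,d(\nu-\mu)\ge W^2$. The function $\tau$ is $2$-Lipschitz and at most $2$, and $\int\tau^2d(\mu+\nu)\le3W^2$. If $u$ attains $\phi(z)$ and $(x,y)\in\Gamma$, then
\[
4|z-u|^2-4|z-x|^2\le\psi(x)-\psi(u)\le|u-y|^2\le2|z-u|^2+2|z-y|^2.
\]
Hence $|z-u|\le\tau(z)$, and therefore
\begin{equation}\label{eq:phi}
\phi(z')-\phi(z)\le8\tau(z)|z-z'|+4|z-z'|^2\qquad\text{for all }z,z'\in Y.
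\end{equation}

Set $\theta_{k,v}:=\one\{\tau(v)\ge8L\rho_k\}$. The measure $\gamma_k(x)$ gives mass at most $\delta^2$ to points farther than $2L\rho_k$ from $x$. So $\sum_v\gamma_k(x,v)\theta_{k,v}$ is at least $\frac12$ when $\tau(x)\ge12L\rho_k$, and at most $\delta^2$ when $\tau(x)<4L\rho_k$. The first fact and $s_0^\theta\ge\delta$ give $\tau\le Ks_0^\theta$. With \eqref{eq:phi} and the second fact, we obtain
\begin{equation}\label{eq:witness}
|\phi(x)-\phi(y)|\le Kd^\theta(x,y)\quad\text{on }V,\qquad\|\theta\|_w^2\lesssim W^2.
\end{equation}

\subsubsection*{Decomposing $\nu-\mu$}
Take $z=\Delta a$. Let $\hat f_{ij}$ be $f_{ij}$ truncated to $[-c_{ij},c_{ij}]$, and let $\hat z_Q$ be $z_Q$ truncated to $[-a_Q,a_Q]$, so that $|z_Q-\hat z_Q|\lesssim(\Delta\sqrt{a_Q})^2$. Define $\hat b_i$ as $b_{i0}$ with $\hat z$ in place of $z$, and put
\[
\varepsilon_{ij}:=\hat f_{ij}-\Big(\hat b_i-\sum_l\hat f_{i-1,l}\Big)R_j.
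\]
Without the truncations this would vanish, by \eqref{eq:reproduce}. The flows $|\hat b_i|$ and $|\hat f_{i-1,l}|$ have load at most $K\beta\pi_i$. So \eqref{eq:R} and \eqref{eq:fit} give
\begin{equation}\label{eq:eps}
|\varepsilon_{ij}|\le Dc_{ij},\qquad\sum_{i,j,e}r_j|\varepsilon_{ij}(e)|\le DE^2.
\end{equation}
By \eqref{eq:reproduce}, the sum $\sum_{i,j}\partial\varepsilon_{ij}$ telescopes to $\sum_j\partial\hat f_{Ij}+\sum_Q\chi_Q^I\hat z_Q\,\partial Q$. Subtract $\hat f_{Ij}$ from $\varepsilon_{Ij}$; this preserves \eqref{eq:eps} because $\pi_I(V)\le K\delta^2$. By \eqref{eq:tele}, we now have
\begin{equation}\label{eq:decomp}
(\nu-\mu)\kappa_0=\sum_{i,j}\partial\varepsilon_{ij}+\sum_Q\zeta_Q\,\partial Q,\qquad\zeta_Q:=z_Q-\chi^I_Q\hat z_Q.
\end{equation}
Here $|\zeta_Q|\le a_Q(\mu)+a_Q(\nu)$ and $\sum_Q\rho_Q^2|\zeta_Q|\lesssim E^2+T_I(V)\le KE^2$.

\subsubsection*{Conclusion}
Integrate $\phi$ against \eqref{eq:decomp}. Since $\kappa_0$ moves points by at most $\delta$, \eqref{eq:phi} shows that the left side contributes at least $W^2-C\delta W$.

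For the first sum, let $\lambda:=E/W<1$. By concavity, $\lambda d^\theta\le d^{\lambda\theta}\le2r_j+(d^{\lambda\theta}-2r_j)_+$. By \eqref{eq:witness}, \eqref{eq:eps}, and \eqref{eq:cap}, this sum contributes at most
\[
K\sum_{i,j,e}|\varepsilon_{ij}(e)|\,d^\theta(e)\le\frac D\lambda\big(E^2+\lambda^2W^2\big)=2DEW.
\]
For the second sum, let $\tau_Q$ be the infimum of $\tau$ on $\{h_Q>0\}$. Then \eqref{eq:phi} gives $|\int\phi\,d(\partial Q)|\lesssim\rho_Q\tau_Q+\rho_Q^2$, while $\sum_Q|\zeta_Q|\tau_Q^2\le m\int\tau^2d(\mu+\nu)\le KW^2$. By Cauchy--Schwarz, this sum contributes at most $KEW$. Altogether $W^2\le DEW$, which proves the theorem. \qed

\end{document}
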